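\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\opt}{\mathbf{opt}}
\newcommand{\E}{\mathop{\mathrm{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Sublinear-Query Approximation Algorithms beyond the LP\\ and NP-Hardness Thresholds for Bounded-Degree CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Yoshida (STOC 2011) proved that a basic LP gives the best approximation of bounded-degree constraint satisfaction problems (CSPs) among algorithms making $o(\sqrt n)$ queries. For general constraints of arity $k$ over an alphabet of size $q$, its ratio is $q^{1-k}$. Improving this exponent is also NP-hard.

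We show that sublinear-query algorithms do improve it.
(i) Every bounded-degree CSP can be approximated within $\Omega(k^{-2}q^{1-k+1/15})$ using $n^{1-\delta}$ queries.
(ii) Given a unique game of any constant value $c$, the same number of queries yields an assignment of value $\Omega(c^{15})$, whatever the alphabet size.
(iii) The loss in (ii) must be polynomial, and for $k=2$ the constant $1/15$ in (i) cannot be raised above $1/4$ with $o(n)$ queries.
The algorithms make no expansion assumption, and all the results are unconditional.
\end{abstract}

\section{Introduction}
An instance of \textsf{Max $k$-CSP}$_q$ has $n$ variables over $[q]=\{1,\dots,q\}$ and a list of constraints, each on at most $k$ variables. The goal is to satisfy as many constraints as possible. In polynomial time, the dependence of the approximation ratio on $q$ is essentially settled. Semidefinite programming gives $\Omega_k(q^{1-k}\log q)$~\cite{KKT,MNT}, while $q^{1-k+\epsilon}$ is NP-hard for every $\epsilon>0$ and suitably large $q$~\cite{MZ}. Under randomized reductions, the hardness carries over to instances of bounded degree~\cite{Tre}.

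We study algorithms that read a vanishing fraction of the instance. In the \emph{bounded-degree model}~\cite{GR02}, each variable occurs in a bounded number of constraints, and a query reveals one constraint at a chosen variable. Yoshida~\cite{Yos11} proved an unconditional analogue of Raghavendra's theorem~\cite{Rag} in this model. A constant number of queries attains the integrality gap of the basic LP, and doing better takes $\Omega(\sqrt n)$ queries once the degree bound is large. For \textsf{Max $k$-CSP}$_q$ this again rules out any ratio above $q^{1-k}$: the $q^{k-1}$ constraints $(x_2-x_1,\dots,x_k-x_1)=a$, for $a\in\mathbb Z_q^{k-1}$, exclude one another, yet the LP satisfies them all.

That theorem leaves open the range between $\sqrt n$ and $n$ queries. Which approximations really require a linear number of queries is a question of Bogdanov, Obata and Trevisan~\cite{BOT}, recently posed in general form by Fei~\cite{Fei}. Since the LP threshold and the NP-hardness threshold have the same exponent, one might expect it to hold throughout the sublinear range. Our main result shows that it fails for every arity.

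An \emph{$(\alpha,\epsilon n)$-approximation algorithm} outputs, with probability at least $2/3$, a number between $\alpha\,\opt(\calI)-\epsilon n$ and the optimum $\opt(\calI)$.

\begin{theorem}\label{thr:main}
There is an absolute constant $c_0>0$ with the following property. For every bounded-degree CSP with alphabet size $q$ and arity at most $k$, where $k\ge2$, and every $\epsilon>0$, there are $\delta>0$ and a
\[
\bigl(c_0\,k^{-2}\,q^{1-k+1/15},\ \epsilon n\bigr)\text{-approximation algorithm}
\]
making $O(n^{1-\delta})$ queries. The algorithm also fixes an assignment with this guarantee, and computes its value at any given variable with $O(n^{1/4})$ further queries.
\end{theorem}

Only queries are counted, and the algorithm performs exhaustive search on the part of the instance it has seen. By the hardness result above, superpolynomial time is unavoidable unless $\mathrm{NP}\subseteq\mathrm{BPP}$. Under that assumption, for large $q$, reading $n^{1-\delta}$ constraints gives a better worst-case ratio than any polynomial-time algorithm gets from reading all of them.

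The heart of the proof concerns \emph{binary} instances, in which every constraint has two distinct variables. The \emph{label graph} of such an instance has a vertex $(v,a)$ for each variable $v$ and label $a$. A constraint on $u,v$ that is satisfied by $(a,a')$ contributes an edge of the same weight between $(u,a)$ and $(v,a')$. Let $\Delta_v$ be the largest weighted degree of a vertex $(v,a)$, and put $W(\calI)=\sum_v\Delta_v$.

\begin{theorem}\label{thr:binary}
There is an absolute constant $c_1>0$ with the following property. For every bounded-degree binary CSP, $B\ge1$ and $\epsilon>0$, there are $\delta>0$ and an algorithm that makes $O(n^{1-\delta})$ queries and fixes an assignment, accessible with $O(n^{1/4})$ queries per variable. If $\opt(\calI)\ge\max\{W(\calI)/B,\epsilon n\}$, then with probability at least $0.9$ the assignment has value at least $c_1B^{-14}\opt(\calI)$.
\end{theorem}

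The ratio here does not involve the alphabet size. In a \emph{$D$-to-$D$ game}, each label of a variable is compatible with at most $D$ labels of the other variable of a constraint. Unique games are the case $D=1$. For such games $W(\calI)\le2Dw_\calI$, where $w_\calI$ is the total weight of the constraints.

\begin{corollary}\label{cor:ug}
Fix $c,\epsilon>0$. Given a bounded-degree $D$-to-$D$ game with $\opt(\calI)\ge cw_\calI$, one can obtain access to an assignment of value $\Omega(c^{15}D^{-14})w_\calI-\epsilon n$ with $O(n^{1-\delta})$ queries, for some $\delta>0$. The constant in $\Omega(\cdot)$ is absolute.
\end{corollary}

On the hardness side, we show that a polynomial loss is necessary.

\begin{theorem}\label{thr:lower}
For every large $q$ there is $c=\Theta(q^{-1/4}/\sqrt{\log q})$ such that, for unique games of degree $q$ over $[q]$, distinguishing $\opt(\calI)\ge cw_\calI$ from $\opt(\calI)\le\frac{2+4\log_2q}{q}w_\calI$ requires $\Omega(n)$ queries.
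\end{theorem}

Thus the best sublinear-query ratio for \textsf{Max 2-CSP}$_q$ lies between $\Omega(q^{-14/15})$ and $\widetilde O(q^{-3/4})$, and the best exponent of $c$ in Corollary~\ref{cor:ug} lies between $4$ and $15$. We do not close these gaps. Our constants are small, so Theorem~\ref{thr:main} improves on the LP only for very large $q$, and $\delta$ depends on the CSP.

\paragraph{Related Work:}
Above $\sqrt n$ queries, most is known about testing satisfiability. Bipartiteness is testable with $\widetilde O(\sqrt n)$ queries~\cite{GR99}, and a CSP is testable with sublinearly many queries exactly when it has bounded width~\cite{Fei,Yos26b}. Nearly satisfiable instances of \textsf{Max Cut} and unique games have been treated on expanders~\cite{PY}, and \textsf{Max Cut} also on clusterable graphs~\cite{JK}. On arbitrary graphs, Yoshida~\cite{Yos26a} handles unique games of value $1-O(1/\log n)$. Corollary~\ref{cor:ug} has a weaker soundness guarantee but applies to every constant value. We know of no earlier sublinear-query algorithm that beats $q^{1-k}$ on all bounded-degree instances. Lower bounds beyond $\sqrt n$ appear in~\cite{BOT,Yos11b,CKKMP,Fei}.

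Our closest algorithmic precedents are the subexponential algorithms of Arora, Barak and Steurer for unique games~\cite{ABS} and of Steurer for $D$-to-$1$ games~\cite{Ste}, which read the whole input. From them we take the alternative between small dense sets and few large eigenvalues, subspace enumeration, and Cheeger rounding for sets of almost perfect expansion. We also use degree reduction~\cite{Tre}, the reduction of arity $k$ to arity two~\cite{MNT}, exhaustive sampling~\cite{AKK,GGR}, and collisions of random walks~\cite{GR99}. Sharing precomputed walks among many requests appears in spectral clustering oracles~\cite{GKLMS} and in~\cite{Yos26b}. The latter also composes oracles at geometrically growing scales, as we do.

\paragraph{Proof Overview:}
After degree reduction, an optimal assignment is a vector with Rayleigh quotient $\Omega(1/B)$ in the normalized label graph. We repeatedly remove the weight lying inside small dense sets. If this destroys half of the optimum, a local algorithm recovers a $B^{-O(1)}$ fraction of it from those sets. Otherwise we reach a graph in which every small set expands, apart from a set $Z$ of exceptional vertices.

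Suppose first that $Z$ is empty. Then walks of length $R=\Theta(\log n)$ spread out quickly, so the relevant part of the optimal vector is determined by numbers placed on a polynomially sparse random set of \emph{landmarks}. We try all choices of these numbers. Comparing the resulting assignments takes about as many samples as there are landmarks, and each sample must find its walks to the landmarks. Meeting in the middle keeps the total cost sublinear.

The main difficulty is that $Z$ is not empty. Even if its density is tiny, most walks of length $\Theta(\log n)$ hit it, and it can dominate their collision probability. So $Z$ has to be pruned. But recognizing a dense set by exploring it costs at least its size, which cancels the saving from having few landmarks. Our main tool is a randomized pruning process that pays roughly the square root of that size. Its tests are recursive, with depth $\Theta(\log n)$, so we cannot afford to reduce their error probability below a constant. We control the errors by a potential function that charges each missed vertex to the vertices that were removed.

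The lower bound compares a planted game with a random one. Adaptivity is handled by a hypercontractive inequality for the part of a polynomial that a decision tree has seen.

\paragraph{Organization:}
Section~\ref{sec:pre} fixes notation and collects tools. Section~\ref{sec:dense} deals with small dense sets, and Section~\ref{sec:prune} gives the pruning process. Theorems~\ref{thr:main} and~\ref{thr:binary} are proved in Section~\ref{sec:round}, and Theorem~\ref{thr:lower} in Section~\ref{sec:lower}. The appendices contain the deferred proofs.

\section{Preliminaries}\label{sec:pre}
\subsection{Definitions}
As in~\cite{Yos11}, a \emph{bounded-degree CSP} fixes an alphabet $[q]$, a set of $\{0,1\}$-valued predicates of arity at most $k$, a degree bound, and an upper bound on the weights. All weights are at least $1$. The query $(v,i)$ returns the $i$-th constraint containing $v$, if there is one. We assume that $n$ is large, since small instances can be read in full. Unless stated otherwise, hidden constants may depend on the CSP, $B$ and $\epsilon$. An algorithm fixes all its random choices in advance, so repeated computations agree. Ties are broken in a fixed order.

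Until the proof of Theorem~\ref{thr:main}, $\calI$ is a binary instance with $\opt(\calI)\ge\max\{W(\calI)/B,\epsilon n\}$. Rounding weights down loses at most a factor of two, so we assume they are integers and view the label graph as a multigraph. At the expense of $c_1$, we assume that $B$ exceeds a large absolute constant. Put
\[
\rho=B^{-7},\quad \theta=\frac{\rho^2}{1152},\quad d=8\Bigl\lceil \frac{B^{15.1}}8\Bigr\rceil,\quad \tau=\frac1{1000B},\quad
b=\Bigl\lceil\frac4\rho\Bigr\rceil,\quad \Gamma=\frac4{\rho^2},\quad \kappa=\lceil\log_4(4d)\rceil .
\]
Let $J\ge8$ be the least integer with
\begin{equation}\label{eq:J}
48J\rho^{-4}\Gamma^\kappa e^{-J/8}\le1,
\end{equation}
and let $\eta=\tau\rho^4/(10^4Jq)$. Then $J$ is at most an absolute constant times $\log^2B$. Hence, for large $B$,
\begin{equation}\label{eq:par}
6Jb\le d^{0.47},\qquad \theta d\ge3200B\log_2(128d),\qquad 2\tau^{-4}\rho^2\le B^{-9.95},\qquad 4d\le B^{15.22}.
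\end{equation}

Replace each variable $v$ by $\Delta_v$ \emph{copies}. There are $N=W(\calI)=\Theta(n)$ copies in all. Let $X$ be the set of the $qN$ pairs (copy, label). An \emph{assignment} is now a set $\sigma\subseteq X$ with one label for each copy, and a \emph{partial assignment} has at most one. We identify sets with their indicator vectors. The norm $\|\cdot\|$ is Euclidean, and $\Pi_S$ is the coordinate projection onto $S$. To \emph{decode} $\sigma$, each variable of $\calI$ takes the label of an independent uniformly random copy (or label $1$ if it has no copy).

\subsection{Basic Tools}
The first tool is a form of Trevisan's degree reduction~\cite{Tre} in which the new degree does not depend on $q$. It is proved in Appendix~\ref{apx:sparse}.

\begin{lemma}\label{lmm:sparse}
There is a random multigraph $H$ on $X$, of maximum degree at most $d$ and with no edge between two labels of one copy, whose edges at any vertex can be listed with $O(1)$ queries. Let $A$ be its adjacency matrix divided by $d$, and let $Q(\sigma)=\ip\sigma{A\sigma}$. With probability at least $0.99$:
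\begin{enumerate}
\item[(a)] some assignment $\sigma^*$ has $Q^*:=Q(\sigma^*)\ge\opt(\calI)/8\ge N/(8B)$;
\item[(b)] every assignment $\sigma$ with $Q(\sigma)\ge\theta Q^*/100$ decodes to expected value at least $Q(\sigma)$.
\end{enumerate}
\end{lemma}

We fix such an $H$ and $\sigma^*$. A \emph{kernel} is a symmetric matrix $M$ with $0\le M\le A$ entrywise. Its rows have sum at most $1$ and at most $d$ nonzero entries, so it is a contraction in $\ell_1$ and in $\ell_2$. Two copies are adjacent if $H$ has an edge between their labels. An object is \emph{$\ell$-local} if its value at a copy is determined by the ball of radius $\ell$ around that copy and the random choices made there. Such a value costs $2^{O(\ell)}$ queries.

A \emph{chain} is a sequence $X=S_0\supseteq S_1\supseteq\cdots$. Given a kernel $M$ and a chain, we write $\Pi_i=\Pi_{S_i}$ and
\begin{equation}\label{eq:K}
K_0=I,\qquad \widetilde K_i=\Pi_{i-1}MK_{i-1},\qquad K_i=\Pi_i\widetilde K_i .
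\end{equation}
Thus $K_i(x,y)$ is the total weight of the walks $y=x_0,\dots,x_i=x$ with $x_j\in S_j$ for all $j$. The second tool says that $K_R$ detects large eigenvalues as well as a true power would.

\begin{lemma}\label{lmm:convex}
If $f$ is supported on $S_R$ and $\|K_R^Tf\|\le\lambda^R\|f\|$, then $\|\Pi_RMf\|\le\lambda\|f\|$.
\end{lemma}
\begin{proof}
Let $f_0=f$ and $f_{j+1}=\Pi_{R-j-1}Mf_j$, so that $f_R=K_R^Tf$. For $j\le R-2$, the vector $f_j$ is supported on $S_{R-j-2}$. Hence
\[
\|f_{j+1}\|^2=\ip{Mf_{j+1}}{f_j}=\ip{f_{j+2}}{f_j}\le\|f_{j+2}\|\,\|f_j\| .
\]
If $f_1\ne0$, the ratios $\|f_{j+1}\|/\|f_j\|$ are therefore nondecreasing, and the first is at most $\lambda$. Finally, $\|\Pi_RMf\|\le\|f_1\|$.
\end{proof}

\section{Removing Small Dense Sets}\label{sec:dense}
A set $Z\subseteq X$ is \emph{$R$-exceptional} for a kernel $M$ if
\[
\|\Pi_{X\setminus Z}Mf\|\le\tfrac\rho2\|f\|\quad\text{for all $f$ supported on at most $(d+1)^R$ vertices of $X\setminus Z$.}
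\]
In a family of sets $S$ with weights $\mu_S\ge0$, the \emph{load} of a vertex $x$ is $\sum_{S\ni x}\mu_S$.

\begin{lemma}\label{lmm:dense}
For every kernel $M$ and $R\ge1$ there are an $R$-exceptional set $Z$ and a weighted family of sets of diameter $O(R)$, which is $O(R)$-local given $M$, such that:
\begin{enumerate}
\item[(a)] every load is at most $1$;
\item[(b)] $\sum_{y\in S}M(x,y)\ge\theta$ for every set $S$ of the family and every $x\in S$;
\item[(c)] if $|Z|>2\eta|X|$, then $\sum_S\mu_S\ip S{MS}\ge\theta|Z|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\rho_0=\rho/4$, and let $T=O(R)$ be the least integer with $4^T\ge(d+1)^R/\eta$. Using \eqref{eq:K}, define a chain by $a_0(x)=\eta$ and
\[
a_i(x)=\eta\rho_0^{-2i}\|\widetilde K_i(x,\cdot)\|^2,\qquad S_i=\Bigl\{x\in S_{i-1}:\sum_{j\le i}a_j(x)\le1\Bigr\}.
\]
Put $Z=X\setminus S_T$. Every row of $K_T$ has norm at most $\rho_0^T/\sqrt\eta$. So if $f$ is supported on at most $(d+1)^R$ vertices of $S_T$, then $\|K_T^Tf\|\le\|f\|_1\rho_0^T/\sqrt\eta\le(2\rho_0)^T\|f\|$. By Lemma~\ref{lmm:convex}, $Z$ is $R$-exceptional.

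Let $\omega_i(x)=1$ on $S_i$ and $\omega_i(x)=0$ outside $S_{i-1}$. For $x\in S_{i-1}\setminus S_i$, choose $\omega_i(x)\in[0,1)$ so that $\sum_{j<i}a_j(x)+\omega_i(x)^2a_i(x)=1$. For each pair $(i,y)\in[T]\times X$, define the nonnegative vectors
\[
\varphi(x)=\omega_i(x)\sqrt\eta\,\rho_0^{-i}\widetilde K_i(x,y),\qquad
\psi(x)=\sqrt\eta\,\rho_0^{-(i-1)}K_{i-1}(x,y),\qquad g=\frac{\varphi+\psi}2 .
\]
Unmarked sums below run over these pairs. At every $x$ we have $\sum\varphi(x)^2\le1$ and $\sum\psi(x)^2\le1$, and hence $\sum g(x)^2\le1$.

Take the nonempty level sets $\{x:g(x)^2>z\}$ of all the vectors $g$, weighted by Lebesgue measure in $z>0$. From each of them, repeatedly delete a vertex that violates (b). The resulting family satisfies (a) and (b). Each set lies within distance $T$ of its vertex $y$, and the construction is $O(T)$-local.

For (c), let $U=\sum\|\varphi\|^2$. Each vertex of $Z$ contributes $1-\eta$, so $U\ge|Z|/2\ge\eta|X|$. Also $\sum\|\psi\|^2\le U+\eta|X|$, which gives $\sum\|g\|^2\le3U/2$. Since $\omega_i\le1$,
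\[
\ip g{Mg}\ge\tfrac12\ip\varphi{M\psi}\ge\tfrac{\rho_0}2\|\varphi\|^2 .
\]
Write $g(x)g(x')$ as the minimum of the two factors times their maximum. As
$\sum\sum_{x,x'}M(x,x')\max\{g(x),g(x')\}^2\le3U$, Cauchy--Schwarz yields
\[
\sum\sum_{x,x'}M(x,x')\min\{g(x),g(x')\}^2\ge\frac{(\rho_0U/2)^2}{3U}=6\theta U .
\]
The left side equals $\sum_S\mu_S\ip S{MS}$ before the deletions. Each deletion lowers $\ip S{MS}$ by at most $2\theta$, and initially $\sum_S\mu_S|S|\le3U/2$. Thus at least $3\theta U\ge\theta|Z|$ remains.
\end{proof}

We apply the lemma in $m=\lceil1/(\theta\eta)\rceil$ rounds, starting from $A_1=A$. Round $j$ applies it to $A_j$ and a length $R_j$, obtains $Z_j$ and a family $\calF_j$, and sets
\[
A_{j+1}(x,y)=A_j(x,y)\Bigl(1-\sum_{S\in\calF_j:\ x,y\in S}\mu_S\Bigr).
\]
We take $R_j=2C^j\lfloor\delta_0\log n\rfloor$. For every integer $C\ge2$, the kernel $A_j$ is $O(R_{j-1})$-local, with a constant that does not depend on $C$. We fix $C$ so large that
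\begin{equation}\label{eq:row}
\text{a row of $A_j$ can be computed with $O(2^{R_j})$ queries.}
\end{equation}
Then we fix $\delta_0>0$ so small that $B^{10R_m}\le\sqrt n$ and that each $O(R_m)$-local assignment constructed below depends, at each copy, on a ball of $O(n^{1/4})$ copies.

The entries of $A_1$ sum to at most $|X|$. By (c), a round with $|Z_j|>2\eta|X|$ lowers this sum by more than $2\theta\eta|X|$. So some round $j^*\le m$ has
\begin{equation}\label{eq:good}
|Z_{j^*}|\le2\eta|X| .
\end{equation}
By (b), each unit of load on a vertex lowers its row sum by at least $\theta$. So the total load of a vertex over all rounds is at most $1/\theta$. This lets us recover a $\Theta(\theta)$ fraction of the value that $\sigma^*$ has lost. The proof is in Appendix~\ref{apx:local}.

\begin{lemma}\label{lmm:local}
There is a random $O(R_m)$-local assignment $\sigma_0$ such that, if $\ip{\sigma^*}{A_{j^*}\sigma^*}\le Q^*/2$, then $Q(\sigma_0)\ge\theta Q^*/100$ with probability $1-o(1)$.
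\end{lemma}

\section{Pruning with Few Queries}\label{sec:prune}
The chain in Lemma~\ref{lmm:dense} is too expensive to evaluate at many vertices. We now build a chain with a similar effect at a much lower cost. The exceptional set appears only in its analysis.

\begin{theorem}\label{thr:prune}
For every kernel $M$ and $R\ge1$ there is a random chain $S_0\supseteq\dots\supseteq S_R$, which is $O(R)$-local given $M$, such that membership in $S_i$ is decided by reading at most $(6Jb)^i$ rows of $M$. If $M$ has an $R$-exceptional set $Z$ with $|Z|\le2\eta|X|$, then
\[
\E|X\setminus S_R|\le\frac{\tau N}{100}\qquad\text{and}\qquad\E\|K_R\|_F^2\le76\rho^{2R-2}|X| .
\]
\end{theorem}

\paragraph{Construction of the chain:}
We use the normalized rows
\[
r_i(x)=\sqrt\eta\,\rho^{-i}K_i(x,\cdot),\qquad \tilde r_i(x)=\sqrt\eta\,\rho^{-i}\widetilde K_i(x,\cdot),
\]
and their squared norms $u_i(x)=\|r_i(x)\|^2$ and $\tilde u_i(x)=\|\tilde r_i(x)\|^2$.

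Suppose that $S_0,\dots,S_{i-1}$ are given. Define random vectors recursively by $Y_0(x)=\sqrt\eta\,e_x$ and
\[
\widetilde Y_j(x)=\frac1{b\rho}\sum_{s=1}^bY_{j-1}(y_s)\quad(j\le i),\qquad Y_j(x)=\one[x\in S_j]\,\widetilde Y_j(x)\quad(j<i).
\]
Here $y_s=y$ with probability $M(x,y)$, and with the remaining probability the summand is zero. All these choices and all recursive samples are independent. For $x\in S_{i-1}$ we have $\E\widetilde Y_i(x)=\tilde r_i(x)$.

A \emph{test} at $x$ is the inner product $\xi\ge0$ of two independent samples of $\widetilde Y_i(x)$. Each $x\in S_{i-1}$ runs $J$ tests $\xi_1,\dots,\xi_J$ with fresh randomness, and stays in $S_i$ with probability $\exp(-\sum_s\xi_s)$.

\medskip
The variance of a test depends on the rows in the recent past of $x$. To track them, let $z_0(x)=\eta$ and
\[
h_i(x)=\tfrac14\max_{y:\,M(x,y)>0}z_{i-1}(y),\qquad z_i(x)=\max\{u_i(x),h_i(x)\},
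\]
where an empty maximum is zero. If $j<i$ and a walk of length $i-j$ leads from $x$ to $y$, then $u_j(y)\le4^{i-j}h_i(x)$. In particular, the triangle inequality gives
\begin{equation}\label{eq:jump}
\tilde u_i(x)\le\Gamma h_i(x).
\end{equation}

\begin{lemma}\label{lmm:test}
Condition on $S_0,\dots,S_{i-1}$ and let $x\in S_{i-1}$. Write $\tilde u=\tilde u_i(x)$ and $L=\max\{1,\tilde u,h_i(x)\}$. Then
\[
1-\exp\Bigl(-\frac{J\tilde u}{8L}\Bigr)\le\Pr[x\notin S_i]\le J\tilde u .
\]
\end{lemma}
\begin{proof}
The upper bound follows from $\E\xi=\tilde u$. For the lower bound we estimate $\E\xi^2$. Independence of the $b$ summands and $b\rho^2\ge4\rho$ give, entrywise,
\[
\Sigma:=\E\bigl[\widetilde Y_i(x)\widetilde Y_i(x)^T\bigr]\le\tilde r_i(x)\tilde r_i(x)^T+\frac1{4\rho}\sum_yM(x,y)\E\bigl[Y_{i-1}(y)Y_{i-1}(y)^T\bigr].
\]
The same inequality holds at the lower levels. For $j<i$, let
$\omega_j(y)=\rho^{j-i}(M\Pi_{i-1}M\cdots\Pi_{j+1}M)(x,y)$, where there are $i-j$ factors $M$. Let $\omega_i$ be the indicator of $x$, and in this proof read $r_i(x)$ as $\tilde r_i(x)$. Unrolling the recursion gives
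\[
\Sigma\le\sum_{j=0}^i4^{j-i}\sum_y\omega_j(y)\,r_j(y)r_j(y)^T,\qquad\text{while}\qquad\sum_y\omega_j(y)r_j(y)=\tilde r_i(x)\ \text{ for each }j .
\]
If $\omega_j(y)>0$, then $\|r_j(y)\|\le2^{i-j}\sqrt L$. Since all the vectors are nonnegative,
\begin{align*}
\E\xi^2=\|\Sigma\|_F^2&\le\sum_{j,j'}4^{j+j'-2i}\sum_{y,y'}\omega_j(y)\omega_{j'}(y')\ip{r_j(y)}{r_{j'}(y')}^2\\
&\le L\sum_{j,j'}2^{j+j'-2i}\sum_{y,y'}\omega_j(y)\omega_{j'}(y')\ip{r_j(y)}{r_{j'}(y')}\le4L\tilde u .
\end{align*}
With $t=1/(4L)$, we get $\E e^{-\xi}\le\E e^{-t\xi}\le1-t\tilde u+2t^2L\tilde u=1-\tilde u/(8L)$. The vertex stays with probability $(\E e^{-\xi})^J$.
\end{proof}

Let $D=\E|X\setminus S_R|$ and $\epsilon_0=e^{-J/8}$. We measure the large rows that have escaped removal by
\[
\Psi_i(x)=z_i(x)^\kappa\,\one[z_i(x)>1],\qquad\Phi=\E\sum_{i=0}^R\sum_x\Psi_i(x).
\]
The next bound has no factor depending on $R$.

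\begin{lemma}\label{lmm:potential}
$\Phi\le4\epsilon_0\Gamma^\kappa D$.
\end{lemma}
\begin{proof}
Condition on $S_0,\dots,S_{i-1}$, fix $x$, and put $P=4^{-\kappa}\sum_{y:M(x,y)>0}\Psi_{i-1}(y)$. Then $h_i(x)^\kappa\one[h_i(x)>1]\le P$. Call $x$ \emph{critical} if $\tilde u_i(x)>\max\{1,h_i(x)\}$.

If $x$ is not critical, or if $x\notin S_i$, then $\Psi_i(x)\le P$. By Lemma~\ref{lmm:test}, a critical vertex stays with probability at most $\epsilon_0\le1/2$. If it stays, \eqref{eq:jump} gives $\Psi_i(x)\le\Gamma^\kappa(1+P)$. Since $\epsilon_0\Gamma^\kappa\le1$, we have in every case
\[
\E\Psi_i(x)\le2P+2\epsilon_0\Gamma^\kappa\Pr[x\in S_{i-1}\setminus S_i].
\]
Remove the conditioning and sum over $x$ and $i\ge1$. As $\Psi_0=0$ and $2d\,4^{-\kappa}\le1/2$, we obtain $\Phi\le\Phi/2+2\epsilon_0\Gamma^\kappa D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thr:prune}]
Let $U=\E\sum_{i=0}^R\sum_xu_i(x)$, and let $U_Z$ be the same sum restricted to $x\in Z$.

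We first bound $U_Z$. Fix $x$ and $i\ge1$. If $\max\{\tilde u_i(x),h_i(x)\}\le1$, then by Lemma~\ref{lmm:test} and $J\ge8$, the vertex is removed at step $i$ with conditional probability at least $\tilde u_i(x)/2$. It is removed at most once, so such steps contribute at most $2$ to $\E\sum_iu_i(x)$. At every other step, $u_i(x)\le\Psi_i(x)$. Adding $u_0(x)=\eta$, we get
\[
U_Z\le3|Z|+\Phi\le6\eta|X|+\Phi .
\]

Next, a column $f$ of $K_{i-1}$ has at most $(d+1)^R$ nonzero entries. Splitting it into its parts on and off $Z$ gives
\[
\rho^{-2}\|\Pi_{X\setminus Z}Mf\|^2\le\tfrac12\|f\|^2+2\rho^{-2}\|\Pi_Zf\|^2 .
\]
Normalizing and summing over columns and steps, we find $U\le\eta|X|+U_Z+U/2+2\rho^{-2}U_Z$. Hence
\[
U\le2\eta|X|+6\rho^{-2}U_Z\le38\rho^{-2}\eta|X|+6\rho^{-2}\Phi .
\]
Since $\sum_x\tilde u_i(x)\le\rho^{-2}\sum_xu_{i-1}(x)$, Lemma~\ref{lmm:test} gives $D\le J\rho^{-2}U$. By Lemma~\ref{lmm:potential} and \eqref{eq:J}, it follows that $6\rho^{-2}\Phi\le U/2$. Therefore $U\le76\rho^{-2}\eta|X|$. This gives
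\[
D\le76J\rho^{-4}\eta qN\le\frac{\tau N}{100},\qquad\E\|K_R\|_F^2\le\frac{\rho^{2R}U}\eta\le76\rho^{2R-2}|X| .
\]

It remains to bound the cost. Let $t_i$ bound the number of rows needed to read the row of $x$ and to decide whether $x\in S_i$. Thus $t_0=1$. A sample of $\widetilde Y_i(x)$ visits at most $b^{i-j}$ vertices at level $j$, so $t_i\le t_{i-1}+2J\sum_{j<i}b^{i-j}t_j$. By induction, $t_i\le(6Jb)^{i-1}(1+4Jb)\le(6Jb)^i$. Every row read lies within distance $i$ of $x$.
\end{proof}

\section{Rounding by Enumeration}\label{sec:round}
We now handle the case left open by Lemma~\ref{lmm:local}.

\begin{lemma}\label{lmm:global}
For each $j\in[m]$ there is a procedure that makes $O(n2^{-R_j}\log^3n)$ queries and fixes an assignment $\sigma_j$, which is $O(R_j)$-local given the stored data. If $j=j^*$ and $\ip{\sigma^*}{A_j\sigma^*}\ge Q^*/2$, then $Q(\sigma_j)\ge Q^*/6$ with probability at least $0.95-o(1)$.
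\end{lemma}
\begin{proof}
Write $R=R_j$. Take the chain of Theorem~\ref{thr:prune} for $M=A_j$, and put
\[
K=K_R,\qquad\bar M=\Pi_RM\Pi_R,\qquad p=B^{-9.95R},\qquad\Lambda=\tau^{-2R-1}.
\]

\emph{The procedure.} Choose two independent sets of \emph{landmarks} $L_1,L_2\subseteq X$, each containing every vertex independently with probability $p$. We may assume that both have size $O(pn)$, since this fails with probability $o(1)$. Also toss a fair coin for each copy.

A \emph{guess} on $L_s$ is an integer vector $\alpha$ supported on $L_s$ with $\|\alpha\|_\infty\le\Lambda/p+1$. Let $\sigma(\alpha)$ be the assignment in which every copy takes its label of largest value in $\bar MK\alpha$. Guesses $\alpha_1$ on $L_1$ and $\alpha_2$ on $L_2$ define a \emph{candidate}, in which each copy follows $\sigma(\alpha_1)$ or $\sigma(\alpha_2)$ according to its coin. There are $\exp(O(pn\log n))$ candidates.

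The quantity $Q(\sigma)$ is a sum over copies of terms in $[0,1]$. We pad the set of copies with dummies of contribution zero, so that every variable has the same known number of them, and sample $\lceil pn\log^2n\rceil$ copies. By Hoeffding's inequality and a union bound, with probability $1-o(1)$ the sample estimates $Q$ within $o(n)$ for all candidates at once. We let $\sigma_j$ be the candidate with the largest estimate.

\emph{Queries.} To evaluate all candidates at one sampled copy, it suffices to know three things for each of $O(1)$ nearby vertices $x$: the row $M(x,\cdot)$, whether $x\in S_R$, and the entries $K(x,y)$ for landmarks $y$. These vertices $x$ do not depend on the landmarks or the guesses.

Explore $H$ to radius $R/2$ around every landmark and every such $x$. By \eqref{eq:par}, this takes $O(pn\log^2n\,(d+1)^{R/2})=O(n2^{-R}\log^2n)$ queries. It reveals all walks $y=x_0,\dots,x_R=x$ of $H$ that start at a landmark. Now $K(x,y)$ can be computed by reading rows and testing membership \emph{only along these walks}.

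For fixed $x$ and $i$, the expected number of distinct vertices $x_i$ on such walks is at most
\[
\min\{d^{R-i},2pd^R\}\le2d^{0.47(R-i)}(pd^R)^{0.53}.
\]
By Theorem~\ref{thr:prune}, \eqref{eq:par} and \eqref{eq:row}, each of them costs $O(d^{0.47i}2^R)$ queries. So the expected cost for $x$ is $O(R(2d)^Rp^{0.53})$. As $pd^R\ge1$, this also covers the test $x\in S_R$. The expected total is
\[
O\bigl(n\log^3n\cdot(2d)^Rp^{1.53}\bigr)=O(n2^{-R}\log^3n),
\]
because $9.95\cdot1.53>15.22$. The procedure gives up, with an arbitrary constant assignment, if it exceeds $100$ times this bound.

\emph{A good candidate exists.} Suppose that $j=j^*$. By \eqref{eq:good}, Theorem~\ref{thr:prune} and Markov's inequality, with probability at least $0.98$ we have
\[
|X\setminus S_R|\le\tau N\qquad\text{and}\qquad\|K\|_F^2=O(\rho^{2R}N).
\]
Fix such a chain. We claim that for every assignment $\sigma$ chosen independently of $L_s$, with probability at least $0.99$ some guess $\alpha$ on $L_s$ satisfies
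\begin{equation}\label{eq:approx}
|\ip{\sigma'}{\bar MK\alpha-\bar M\sigma}|\le4\tau N\quad\text{for all assignments }\sigma'.
\end{equation}
We pass from $\sigma$ to $K\alpha$ in four steps. Since $\|\sigma'\|=\sqrt N$ and $\|\sigma'\|_\infty=1$, and since $\bar M$ and $K$ are contractions in $\ell_1$ and $\ell_2$, each step costs at most $\tau N$.
\begin{enumerate}
\item Project $\Pi_R\sigma$ onto the span of the left singular vectors of $K$ with singular value at least $\tau^R$. The projection equals $K\beta$ for some $\beta$ with $\|\beta\|\le\tau^{-R}\sqrt N$. The remainder $f$ is supported on $S_R$ and satisfies $\|K^Tf\|\le\tau^R\|f\|$. By Lemma~\ref{lmm:convex}, $\|\bar Mf\|\le\tau\sqrt N$.
\item Obtain $\beta'$ from $\beta$ by zeroing the entries of absolute value above $\Lambda$. Then $\|\beta-\beta'\|_1\le\|\beta\|^2/\Lambda\le\tau N$.
\item Let $\beta''=\Pi_{L_s}\beta'/p$. By \eqref{eq:par},
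$\E\|K(\beta''-\beta')\|^2\le\Lambda^2\|K\|_F^2/p=O(2^{-R}N)$.
So $\|K(\beta''-\beta')\|\le\tau\sqrt N$ with probability at least $0.99$.
\item Round $\beta''$ to the nearest integer vector $\alpha$. Then $\|\alpha-\beta''\|_1\le|L_s|\le\tau N$.
\end{enumerate}
This proves the claim. The assignment $\sigma(\alpha)$ maximizes $\ip{\cdot}{\bar MK\alpha}$, so \eqref{eq:approx} implies
$\ip{\sigma(\alpha)}{\bar M\sigma}\ge\ip{\sigma^*}{\bar M\sigma}-8\tau N$.

Apply this to $\sigma^*$ and $L_1$ to get $\alpha_1$, and then to $\sigma(\alpha_1)$ and $L_2$ to get $\alpha_2$. Since $\bar M$ is symmetric and $N\le8BQ^*$,
\[
\ip{\sigma(\alpha_2)}{A\sigma(\alpha_1)}\ge\ip{\sigma^*}{\bar M\sigma^*}-16\tau N\ge\frac{Q^*}2-18\tau N\ge0.35\,Q^* .
\]
Over the coins, the candidate defined by $\alpha_1,\alpha_2$ has expected $Q$-value at least half of this. By the bounded differences inequality, its value is at least $0.175Q^*-o(n)$ with probability $1-o(1)$. As $Q^*=\Omega(n)$, we conclude that $Q(\sigma_j)\ge Q^*/6$.
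\end{proof}

\begin{proof}[Proof of Theorem~\ref{thr:binary}]
Construct $H$, the assignment $\sigma_0$ of Lemma~\ref{lmm:local}, and the assignments $\sigma_1,\dots,\sigma_m$ of Lemma~\ref{lmm:global}. The algorithm does not need to know $j^*$. With probability at least $0.94-o(1)$, the conclusions of Lemma~\ref{lmm:sparse} hold and one of these assignments has $Q$-value at least $\theta Q^*/100$.

Decode all of them. By Lemma~\ref{lmm:sparse} and bounded differences, one decoded assignment has value at least $\theta\,\opt(\calI)/800-o(n)$. Estimate each value within $o(n)$ from $\lceil\log n\rceil$ random variables, and keep the best. Since $\theta=B^{-14}/1152$ and $\opt(\calI)\ge\epsilon n$, the guarantee follows. Every $R_j$ is $\Theta(\log n)$, so the number of queries is $O(n^{1-\delta})$ for some $\delta>0$. The access cost is $O(n^{1/4})$ by the choice of $\delta_0$.
\end{proof}

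\begin{proof}[Proof of Theorem~\ref{thr:main}]
We construct three assignments, estimate their values by sampling, and keep the best. We output its estimate minus an $o(n)$ error bound. This is at most $\opt(\calI)$ with probability $1-o(1)$. For the lower guarantee we may assume that $\opt(\calI)\ge\epsilon n$.

The first assignment maximizes the weight of satisfied constraints that have only one distinct variable. It is computed variable by variable. If its value is less than $\opt(\calI)/2$, then an optimal assignment gains at least $\opt(\calI)/2$ from the other constraints.

To handle that case, declare each variable \emph{free} with probability $2/k$, and give the others uniformly random labels. Keep the constraints in which the first two distinct variables, and no others, are free. Substituting the random labels gives a bounded-degree binary instance $\calI'$, whose oracle is simulated with constant overhead. A constraint is kept, with its random labels equal to the optimal ones, with probability at least
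\[
(2/k)^2(1-2/k)^{k-2}q^{2-k}\ge4e^{-2}k^{-2}q^{2-k}.
\]
By bounded differences, $\opt(\calI')\ge\opt(\calI)/(4k^2q^{k-2})$ with probability $1-o(1)$.

Let $B=q^{1/15}$. The second assignment comes from Theorem~\ref{thr:binary}, applied to $\calI'$ with $B$ and $\epsilon/(4k^2q^{k-2})$. If $W(\calI')\le B\,\opt(\calI')$, it has value at least $c_1q^{-14/15}\opt(\calI')$ with probability at least $0.9$.

In the third assignment, each free variable $v$ takes a label of degree $\Delta_v$ with probability $1/2$, and a uniformly random label otherwise. Its expected value is at least $W(\calI')/(4q)$, and its value is concentrated within $o(n)$. If $W(\calI')>B\,\opt(\calI')$, this expectation is at least $q^{-14/15}\opt(\calI')/4$.

In every case we obtain the ratio $\Omega(k^{-2}q^{2-k-14/15})$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}
We prove Theorem~\ref{thr:lower}, for even $n$, by Yao's principle.

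\paragraph{Construction of the distributions:}
Let $G$ be the union of $q$ independent uniform perfect matchings between two sets of $n/2$ variables. The query $(v,i)$ returns the constraint on the edge of the $i$-th matching at $v$. An edge $e=uv$ carries the constraint $x_u-x_v=b_e$ over $\mathbb Z_q$.

In the \emph{null} distribution, the $b_e$ are independent and uniform. In the \emph{planted} distribution, we first choose $x$ uniformly. Independently for each edge, we then set $b_e=x_u-x_v$ with probability $\gamma$, and choose $b_e$ uniformly otherwise. The parameters are
\[
\omega=\frac1{32\sqrt q},\qquad s=\lceil\ln q\rceil,\qquad\gamma=\sqrt{\frac{\omega}{8\mathrm es}} .
\]

For a set $F$ of edges, let $\ell(F)$ be its cycle rank. Fix a small $\beta=\beta(q)>0$. Let $\calF$ be the family of nonempty bridgeless edge sets of $G$ of size at most $\beta n$. We need two lemmas, both proved in Appendix~\ref{apx:lower}.

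\begin{lemma}\label{lmm:tree}
Let a decision tree read independent uniform signs $\chi_e$, and let $E$ be the set of indices it reads. Given real numbers $a_F$ and positive numbers $v_F$ for $F$ in a family $\calF$, put
\[
f_E=\sum_{F\in\calF,\,F\subseteq E}a_F\prod_{e\in F}\chi_e,\qquad V_E=\sum_{F\in\calF,\,F\subseteq E}v_F .
\]
Then, for every integer $s\ge2$ and with the convention $0/0=0$,
\[
\E\frac{f_E^{2s}}{V_E^{s-1}}\le\sum_{F\in\calF}(2s)^{s|F|}\frac{a_F^{2s}}{v_F^{s-1}} .
\]
\end{lemma}

\begin{lemma}\label{lmm:count}
Let $E$ be the set of edges seen by a deterministic algorithm making at most $\beta n$ queries. If $\beta$ is small enough, then with probability at least $0.97$ under the null distribution,
\[
\sum_{F\in\calF}(\omega/q)^{|F|}q^{2s\ell(F)}\le\exp(1600q^{2s})\qquad\text{and}\qquad\sum_{F\in\calF,\,F\subseteq E}\omega^{|F|}\le\sqrt\beta .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thr:lower}]
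With probability $1-o(1)$, a planted instance has value at least $cw_\calI$ for $c=\gamma/2$. In a null instance, a fixed assignment satisfies $n/2$ of the $qn/2$ constraints in expectation. By \eqref{eq:chernoff} below and a union bound, with probability $1-o(1)$ no assignment satisfies more than $n+2n\log_2q$. It remains to show that $\beta n$ queries cannot distinguish the two distributions.

Write $I_e(a)=\one[x_u-x_v=a]$ for $e=uv$. Given $G$, the likelihood ratio of a transcript, planted over null, is
\[
\mathcal L=\E_x\prod_{e\in E}\bigl(1+\gamma(qI_e(b_e)-1)\bigr)=\sum_{F\subseteq E}\gamma^{|F|}\E_x\prod_{e\in F}\bigl(qI_e(b_e)-1\bigr).
\]
A term vanishes if $F$ has a bridge, as one sees by shifting $x$ by a uniform constant on one side of the bridge.

We work under the null distribution. Generate each $b_e$ by drawing independent uniform values $b_e^+,b_e^-$ and a sign $\chi_e$ that selects one of them. Put
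\[
a_F=\gamma^{|F|}\E_x\prod_{e\in F}q\bigl(I_e(b_e^+)-I_e(b_e^-)\bigr),\qquad v_F=\omega^{|F|}.
\]
The unselected values are uniform and independent of the instance. Averaging $f_E$ over them therefore gives $\mathcal L-1$. Expanding the product and using a spanning forest of $F$ gives $|a_F|\le(2\gamma)^{|F|}q^{\ell(F)}$.

Given $G$ and all the values $b_e^\pm$, the algorithm is a decision tree on the signs. Since $(2s)^s(2\gamma)^{2s}\omega^{1-s}=\omega\mathrm e^{-s}\le\omega/q$, the right side of Lemma~\ref{lmm:tree} is at most the first sum in Lemma~\ref{lmm:count}. Let $\mathcal E$ be the event of that lemma, which depends only on $G$ and $E$. The statistical distance between the transcripts is at most
\[
\E(1-\mathcal L)_+\le0.03+\E\bigl[|f_E|\one_{\mathcal E}\bigr]\le0.03+\bigl(\beta^{(s-1)/2}\exp(1600q^{2s})\bigr)^{1/(2s)} .
\]
This is less than $0.1$ when $\beta$ is small enough.
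\end{proof}

\appendix
\section{Proof of Lemma~\ref{lmm:sparse}}\label{apx:sparse}
If $Y$ is a sum of independent indicators with mean at most $\mu$, then $\E2^Y\le e^\mu$. Hence
\begin{equation}\label{eq:chernoff}
\Pr[Y\ge2\mu+z]\le2^{-z}.
\end{equation}

Let $r=d/8$. For every edge $(u,a)(v,a')$ of the label graph, perform $r$ independent \emph{trials}. A trial picks a uniform copy of $u$ and a uniform copy of $v$, and joins their labels $a$ and $a'$. Call the resulting multigraph $H_0$. Every vertex has expected degree at most $r$.

Let $\mu(S)$ be the expected number of edges of $H_0$ inside $S$, and put $\lambda=\log_2(64d)$. Call $S$ \emph{bad} if it is connected in $H_0$ and spans more than $2\mu(S)+\lambda|S|$ edges. Fix $s_0$ with $q\,32^{-s_0}\le1/(1000d)$. Obtain $H$ from $H_0$ by deleting all edges at the vertices that have degree above $d$ or lie in a bad set of size at most $s_0$. This needs only a bounded neighborhood in $\calI$.

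We claim that a fixed vertex lies in a bad set of size $s$ with probability at most $32^{-s}$, even after conditioning on the outcome of one trial. Such a set has a spanning tree rooted at the vertex, and there are at most $4^{s-1}$ ordered tree shapes. For each shape, the probabilities of the ways to realize it by distinct trials sum to at most $(r+1)^{s-1}$. Given a realization, the remaining trials must put more than $2\mu(S)+(\lambda-1)s$ edges into its vertex set $S$. By \eqref{eq:chernoff}, the total probability is at most $(8r\,2^{1-\lambda})^s=32^{-s}$.

For (a), let $\sigma^*$ give each copy the optimal label of its variable. It spans $r\,\opt(\calI)$ edges of $H_0$. By Markov's inequality and the claim, each of them survives with probability at least $1-2/8-2/31>2/3$. One trial affects the survival of $O(1)$ edges, so at least half survive with probability $1-o(1)$. Thus $Q^*\ge r\,\opt(\calI)/d=\opt(\calI)/8$.

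For (b), the claim and Markov's inequality show that, with probability at least $0.999$, at most $N/d$ vertices lie in bad sets of size above $s_0$. Consider the components of the subgraph of $H$ induced by an assignment $\sigma$. The bad components together span at most $N$ edges, so
\[
\tfrac d2Q(\sigma)\le2\mu(\sigma)+(\lambda+1)N .
\]
The expected decoded value is $\mu(\sigma)/r\ge2Q(\sigma)-4(\lambda+1)N/d$. By \eqref{eq:par} and (a), the last term is at most $\theta Q^*/100$. \qed

\section{Proof of Lemma~\ref{lmm:local}}\label{apx:local}
Pool the families $\calF_1,\dots,\calF_m$ and give their sets the weights $\nu_S=\theta\mu_S$. Every $\nu$-load is then at most $1$. Since $A_j\le A$ for all $j$, the hypothesis implies
\[
F^*:=\sum_S\nu_SQ(\sigma^*\cap S)\ge\theta\bigl(Q^*-\ip{\sigma^*}{A_{j^*}\sigma^*}\bigr)\ge\theta Q^*/2 .
\]
Different sets may compete for the same copy. We resolve this by the standard subgradient method with prices.

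Let $\zeta=\theta/(16Bq^2)$ and $T=\lceil3/\zeta\rceil$. Every copy $v$ starts with price $\pi_v=0$. In each step $t\in[T]$, every set $S$ chooses a partial assignment $\sigma_{S,t}\subseteq S$ that maximizes its $Q$-value minus the total price of the copies it uses. Let $\ell_v\in[0,q]$ be the total weight $\nu_S$ of the sets whose choice uses $v$. We then replace $\pi_v$ by $\max\{0,\pi_v+\zeta(\ell_v-1)\}$.

Dropping one vertex lowers $Q$ by at most $2$, so a copy of price above $2$ is not used. Hence prices never exceed $2+\zeta q\le3$. It follows that the average of $\ell_v$ over the steps is at most $1+3/(\zeta T)\le2$.

Comparing the choice of $S$ with $\sigma^*\cap S$ gives, in every step,
\[
\sum_S\nu_SQ(\sigma_{S,t})\ge F^*+\sum_v\pi_v(\ell_v-1).
\]
A step increases $\pi_v^2$ by at most $2\zeta\pi_v(\ell_v-1)+\zeta^2q^2$. So the average of $\pi_v(\ell_v-1)$ over the steps is at least $-\zeta q^2/2$. Therefore
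\[
\frac1T\sum_{S,t}\nu_SQ(\sigma_{S,t})\ge F^*-\frac{\zeta q^2N}2\ge\frac{\theta Q^*}4 .
\]

Now select each pair $(S,t)$ independently with probability $\nu_S/(8T)$. A copy used by exactly one selected partial assignment takes the label given there, and any other copy takes label $1$. This defines $\sigma_0$. A given copy is used by some other selected pair with probability at most $1/4$, so each edge of a selected partial assignment is retained with probability at least $1/2$. Thus $\E Q(\sigma_0)\ge\theta Q^*/64$.

As $T$ is constant, $\sigma_0$ is $O(R_m)$-local. The contribution of one copy to $Q(\sigma_0)$ is independent of all but $O(\sqrt n)$ of the others. The variance is therefore $O(n^{3/2})$, and Chebyshev's inequality completes the proof. \qed

\section{Proofs from Section~\ref{sec:lower}}\label{apx:lower}
\subsection{Proof of Lemma~\ref{lmm:tree}}
Let $E'$ be the set of indices read so far. For a set $U$ disjoint from $E'$, put
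\[
f(U)=\sum_{F\setminus E'=U}a_F\prod_{e\in F\cap E'}\chi_e,\qquad V(U)=\sum_{F\setminus E'=U}v_F ,
\]
where $F$ ranges over $\calF$. We show that $\sum_U(2s)^{s|U|}f(U)^{2s}/V(U)^{s-1}$ is a supermartingale.

Suppose that $e$ is read next. For $U\not\ni e$, write $U'=U\cup\{e\}$. The new values are $f(U)+\chi_ef(U')$ and $V(U)+V(U')$. The two-point hypercontractive inequality~\cite[Chapter~9]{OD} states that $\E(a+\chi a')^{2s}\le(a^2+(2s-1)a'^2)^s$. Together with H\"older's inequality, it gives
\[
\frac{\E\bigl(f(U)+\chi_ef(U')\bigr)^{2s}}{(V(U)+V(U'))^{s-1}}
\le\frac{\bigl(f(U)^2+2sf(U')^2\bigr)^s}{(V(U)+V(U'))^{s-1}}
\le\frac{f(U)^{2s}}{V(U)^{s-1}}+(2s)^s\frac{f(U')^{2s}}{V(U')^{s-1}} .
\]
Multiplying by $(2s)^{s|U|}$ and summing over $U$ proves the supermartingale property. The initial value is the right side of the lemma. The term $U=\emptyset$ of the final value is $f_E^{2s}/V_E^{s-1}$. \qed

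\subsection{Proof of Lemma~\ref{lmm:count}}
While at most $\beta n$ edges have been exposed, a new matching edge ends at any given vertex with probability at most $4/n$.

Describe a connected subgraph with $j\le\beta n$ edges and cycle rank $\ell\ge1$ by a search from a root. There are $n$ roots and at most $4^j$ choices for the numbers of new edges at successive vertices. There are $q^j$ choices of matchings and at most $2^j$ choices of which edges close cycles. Each closing edge hits an earlier vertex with probability at most $4j/n$. So the expected number of such subgraphs is at most
\begin{equation}\label{eq:first}
n(8q)^j(4j/n)^\ell .
\end{equation}
For small $\beta$, the first sum of the lemma, restricted to connected $F$, thus has expectation at most $\sum_j(8\omega)^j\,8jq^{2s}\le16q^{2s}$. The full sum is at most the exponential of the restricted one. This gives the first bound with probability at least $0.99$.

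A connected subgraph with more than twice as many edges as vertices has $\ell>j/2+1$. By \eqref{eq:first}, the expected number of these with $j\le\beta n$ is at most $\sum_{j\le\beta n}8j(8q)^j(4j/n)^{j/2}=o(1)$. If there are none, Hall's theorem gives an orientation of $E$ with out-degrees at most $2$. We count only the queries made while the exposed graph has such an orientation, and let $E_0$ be the last exposed graph that has one. Fix that orientation.

Call $(F',u,v)$ \emph{closable} if $F'\subseteq E_0$ and adding a new edge $uv$ to $F'$ gives a connected bridgeless graph. We count these triples for $|F'|=j-1$. By Robbins' theorem, $F'+uv$ has a strongly connected orientation. Reversing it if necessary, we may assume that at most $j/2$ edges of $F'$ disagree with the orientation of $E_0$.

A directed search from the head of $uv$ finds all of $F'$. There are at most $2\beta n$ roots, $4^j$ sequences of out-degrees, and $2^j$ patterns of agreement. An agreeing edge has at most $2$ choices, and a disagreeing edge has at most $q$. Finally, there are at most $2j$ choices for $(u,v)$. So there are at most $4\beta nj(16\sqrt q)^j$ closable triples.

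Every connected bridgeless $F\subseteq E$ is created when a query at $u$ ends at $v$, for some closable triple $(F',u,v)$. A triple can be completed by at most $q$ queries, each with conditional probability at most $4/n$. Hence the expected sum of $\omega^{|F|}$ over the connected sets created by the counted queries is at most
\[
\frac{4q}n\sum_j4\beta nj(16\omega\sqrt q)^j\le32q\beta .
\]
With probability at least $0.99-o(1)$, the second sum of the lemma is therefore at most $\exp(3200q\beta)-1$. This is at most $\sqrt\beta$ for small $\beta$. \qed

\end{document}
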